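# Ratner's theorems over local fields of large positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a local field of characteristic $p>n^7$, and let $H\subset \mathrm{GL}_n(k)$ be generated by unipotent flows $t\mapsto\exp(tX)$. We prove that every $H$-ergodic probability measure on $\mathrm{GL}_n(k)/\Gamma$ is homogeneous, for every discrete subgroup $\Gamma$. For arithmetic lattices we also prove equidistribution of unipotent orbits and Raghunathan's conjecture on $H$-orbit closures.

## 1. Introduction

Throughout, $k$ is a local field of characteristic $p$, $G=\mathrm{GL}_n(k)$, $\mathfrak g=M_n(k)$, and
$$n\ge2,\qquad p>n^7 .$$
For nilpotent $X\in\mathfrak g$ put $\exp X=\sum_{j<n}X^j/j!$. An *exponential subgroup* is a group $\exp\mathfrak u$, where $\mathfrak u$ is a $k$-Lie algebra of nilpotent matrices. In characteristic zero this definition gives all unipotent algebraic subgroups. Here it includes the image of every homomorphism $k\to G$ given by polynomials of degree less than $p$.

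A probability measure is *homogeneous* if it is carried by one closed orbit of its stabilizer.

**Theorem A.** Let $\Gamma\subset G$ be discrete, and let $H\subset G$ be generated by exponential subgroups. Every $H$-invariant, $H$-ergodic probability measure on $G/\Gamma$ is homogeneous.

This covers $G'/\Gamma$ for every closed subgroup $G'$ containing $H$ and $\Gamma$.

**Theorem B.** Let $k=\mathbb F_q((\theta^{-1}))$ and $A=\mathbb F_q[\theta]$. Let $G'\subset \mathrm{SL}_n(k)$ be a closed subgroup, let $\Gamma\subset\mathrm{SL}_n(A)$ be a lattice in $G'$, and let $x\in G'/\Gamma$.

1. If $U\subset G'$ is exponential, the uniform measures on $U_rx$ converge to a homogeneous probability measure with support $\overline{Ux}$. Here $(U_r)$ comes from any scale in the sense of §3. For $U=\exp(kX)$ one may take $U_r=\{\exp tX:|t|\le q^r\}$.
2. If $H\subset G'$ is generated by exponential subgroups, then $\overline{Hx}=Jx$ for a closed subgroup $J\supset H$, and $Jx$ carries a $J$-invariant probability measure.

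### Previous results

In characteristic zero these are Ratner's theorems [R1–R3]; see also Margulis–Tomanov [MT]. In positive characteristic the best results we know of are the following.

- Mohammadi [M1] proved that bounded orbits of the isotropic ternary orthogonal group in the space of lattices are closed, for $p\neq2$.
- Mohammadi [M2] treated horospherical subgroups. Einsiedler–Mohammadi [EM] classified joinings of maximal horospherical subgroups and deduced a special case of Raghunathan's conjecture.
- Einsiedler–Ghosh [EG] classified measures invariant under semisimple groups in large characteristic.
- Mohammadi–Salehi Golsefidy [MS] removed that restriction on the characteristic. More generally, they classified $SU$-invariant, $U$-ergodic measures, where $S$ is a split torus of an isotropic simple group and $U$ is the horospherical subgroup it expands.

Each of these results needs a horospherical structure or invariance under a diagonalizable element. The introduction of [MS] records the unipotent classification as unavailable, and suggests that it is plausible in large characteristic.

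Theorem A settles that problem for exponential groups, with an explicit polynomial bound on $p$. Theorem B adds equidistribution and orbit closures. We do not treat $p\le n^7$, or Frobenius-twisted groups such as $\{\exp(tX+t^pX')\}$.

### Method

The starting point is the key idea of [M1, §4]. The divergence of two nearby unipotent orbits is described by a quasi-regular map whose degree is bounded independently of $p$. Inseparability can obstruct the resulting extra invariance only if $p$ is at most this degree, which in [M1] is 4. We use an explicit cross-section to bound all such degrees by $n^7$, whatever the acting group.

The sequence of drift, entropy and transversality arguments comes from [MT], which builds on work of Margulis and Ratner. Our algebra $\mathfrak f$ is an infinitesimal version of their group $\mathcal F(s)$. We replace characteristic-zero structure theory by one extremal choice: an element whose eigenvalues have as many distinct absolute values as possible. Theorem B uses the linearization method of Dani–Margulis [DM], with rational hulls as in Tomanov [T]. The use of exponential subgroups in large characteristic goes back to Nori [N].

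## 2. Algebraic preliminaries

Let $\mathcal O$ be the valuation ring of $k$ and $\pi$ a uniformizer. The norm of a matrix or polynomial is the largest absolute value of an entry or coefficient. For polynomials of bounded degree, boundedness or convergence on an open set is equivalent to the same property of the coefficients.

### Exponents

A nilpotent $X$ is an *exponent* of a subgroup $L$ if $\exp(kX)\subset L$. When $L$ is closed, its exponents form a closed set. We write $\mathfrak h$ for their span and $L^u$ for the closed group generated by the corresponding flows.

Since $p>2n$, we have $\mathrm{Ad}(\exp tX)=\sum_{j\le 2n-2}t^j(\mathrm{ad}X)^j/j!$. So a subspace of $\mathfrak g$ is invariant under $\exp(kX)$ exactly when it is invariant under $\mathrm{ad}X$. In particular, $\mathfrak h$ is a Lie algebra normalized by $L$.

By Kolchin's theorem, a group of unipotent matrices is conjugate into the upper unitriangular group. In that group the Baker–Campbell–Hausdorff (BCH) formula holds, and $\log$ matches subgroups with Lie subrings. This is the Lazard correspondence, valid because the nilpotency class is less than $p$ [K, Ch. 10].

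**Lemma 2.1.** Let $N$ be a group of unipotent matrices.

(a) The exponents of $N$ form a $k$-Lie algebra.

(b) If $Z(t)=\sum_{j=1}^{p-1}Z_jt^j$ lies in $\log N$ for all $t\in k$, then every $Z_j$ is an exponent of $N$.

*Proof.* The exponents form the largest $k$-subspace of the Lie ring $\log N$, and $t[X,Y]=[tX,Y]$. This gives (a).

For (b), we have $Z_jt^j=-\sum_{e\in\mathbb F_p^\times}e^{-j}Z(et)\in\log N$. The $(j-1)$-st finite difference of $t^j$ is $j!\,t+\text{const}$. Hence $kZ_j\subset\log N$. ∎

### A cross-section of bounded degree

Fix an ordered decomposition $k^n=E_1\oplus\dots\oplus E_\ell$. Write $\mathfrak g=\mathfrak g^-\oplus\mathfrak g^0\oplus\mathfrak g^+$ for the strictly lower, diagonal and strictly upper blocks. Let $D$ be the block diagonal group, and put
$$W^\pm=1+\mathfrak g^\pm,\qquad P^\pm=DW^\pm,\qquad \mathfrak p^\pm=\mathfrak g^0\oplus\mathfrak g^\pm .$$
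Let $\Delta$ be the product of the $\ell$ leading principal block minors, and put $\delta=\Delta^{n-1}$. Then $\{\delta\ne0\}=P^-W^+$.

**Lemma 2.2.** Let $V=\exp\mathfrak v\subset W^+$ be exponential. There is a complement $\mathfrak r$ of $\mathfrak v$ in $\mathfrak g^+$ such that each $g$ with $\delta(g)\neq0$ has a unique expression
$$g=b(g)\exp Z(g)\exp Y(g),\qquad b(g)\in P^-,\ Z(g)\in\mathfrak r,\ Y(g)\in\mathfrak v .$$
Put $c=b\exp Z$. Then $\delta,\ \delta b,\ \delta Z,\ \delta Y,\ \delta c$ are polynomials of degree at most $n^3$, and $\delta,\ \delta Z,\ \delta c$ are right $V$-invariant.

If $a$ is scalar on each $E_i$ and normalizes $V$, we may take $\mathfrak r$ to be $a$-invariant. The decomposition then commutes with conjugation by $a$.

*Proof.* Let $\mathfrak w_h$ be the span of the blocks $(i,j)$ with $j-i\ge h$. Choose $\mathfrak r$ so that $\mathfrak w_h=(\mathfrak v\cap\mathfrak w_h)\oplus(\mathfrak r\cap\mathfrak w_h)$ for all $h\geq1$. This can be done $a$-invariantly, since $\mathrm{Ad}\,a$ is diagonalizable.

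Write $g=bw$ with $w\in W^+$. By Cramer's rule, $\Delta w$ is a polynomial in $g$ of degree $\deg\Delta\le n(n+1)/2$. The equation $w=\exp Z\exp Y$ reads
$$Z+Y=\log w-(\text{brackets in }Z,Y).$$
It determines $Z$ and $Y$ successively modulo $\mathfrak w_2,\mathfrak w_3,\dots$. By induction they are polynomials in $w-1$ whose part of degree $j$ takes values in $\mathfrak w_j$. The same holds for $\exp(-Y)$ and $w^{-1}$. All four therefore have degree at most $n-1$ in $w-1$. The degree bounds follow from $b=gw^{-1}$ and $c=g\exp(-Y)$. The remaining claims follow from uniqueness. ∎

### Slopes

The *slopes* of $s\in G$ are the distinct absolute values of its eigenvalues. Whenever we fix $s$, we replace it by a positive power so that its slopes are $|\pi|^{-m_i}$ with integers $m_1>\dots>m_\ell$. We then use the corresponding decomposition $k^n=\bigoplus E_i$.

Write $s=a\kappa$, where $a$ acts on $E_i$ by $\pi^{-m_i}$. The element $\kappa\in D$ generates a relatively compact group. Choose bases of the $E_i$ so that $\kappa\in\mathrm{GL}_n(\mathcal O)$. We use the following elementary facts.

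- $\mathrm{Ad}\,a$ expands $\mathfrak g^+$, contracts $\mathfrak g^-$ and fixes $\mathfrak g^0$.
- Every $s$-invariant subspace of $\mathfrak g$ is invariant under $a$ and $\kappa$.
- Every $a$-invariant subspace is the sum of its intersections with $\mathfrak g^-,\mathfrak g^0,\mathfrak g^+$.
- For any subspace $E\subset\mathfrak g$, all limit points of $\mathrm{Ad}(s^m)E$ as $m\to\infty$ are $a$-invariant.

For the rest of this section, $L$ is a closed subgroup and $s\in L$. Let $\mathfrak h^\pm$ be the Lie algebra of exponents of $L$ in $\mathfrak g^\pm$, and put $H^\pm=\exp\mathfrak h^\pm$. The cross-section for $H^+$ is always taken with $\mathfrak r$ invariant under $a$.

A *curve in $L$* is a map $\gamma=R/e$, where $R\in M_n(k[t])$ and $e\in k[t]$ have degree at most $n^4$, such that $e(0)\ne0$, $\gamma(0)=1$, and $\gamma(t)\in L$ whenever $e(t)\neq0$. Let $\mathcal C\subset L$ be the group generated by the values of all curves in $L$. It contains every exponential subgroup of $L$.

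**Lemma 2.3.** A curve $\gamma$ in $L$ satisfies $\gamma(t)\in H^-(L\cap D)H^+$ for all but finitely many $t$. Moreover, $\mathfrak h=\mathfrak h^-\oplus(\mathfrak h\cap\mathfrak g^0)\oplus\mathfrak h^+$.

*Proof.* Use the cross-section for $H^+$. Then $Z(\gamma(t))=B(t)/d(t)$, where $d$ is a polynomial with $d(0)=1$, and $B$ is an $\mathfrak r$-valued polynomial of degree at most $n^7$ with $B(0)=0$.

Suppose $B\ne0$. We can choose $\varepsilon_m\to0$ in $k$ so that $\mathrm{Ad}(a^m)B(\varepsilon_mt)$ has norm between $|\pi|^{n^7}$ and $1$. Along a subsequence these polynomials converge to some $B_\infty\neq0$, and $\kappa^m\to\kappa_\infty$. Conjugation by $s^m$ does not expand $\mathfrak p^-$, so
$$s^m c(\gamma(\varepsilon_mt))s^{-m}\longrightarrow \exp\big(\mathrm{Ad}(\kappa_\infty)B_\infty(t)\big)$$
for each $t$. The limit lies in $L\cap W^+$. Since $\kappa_\infty$ normalizes $\mathfrak h^+$, Lemma 2.1(b) puts the coefficients of $B_\infty$ in $\mathfrak h^+\cap\mathfrak r=0$. This is a contradiction.

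Thus the $W^+$-component of $\gamma(t)$ lies in $H^+$. Applying this to the transposes of $L,s,\gamma$ handles the $W^-$-component.

Differentiating $\gamma(t)=\exp tX$ at $0$ gives $\mathfrak h\subset\mathfrak h^-+\mathfrak g^0+\mathfrak h^+$. This proves the last claim. ∎

Let $\mathfrak f$ be the largest $\mathrm{ad}\,\mathfrak h$-invariant subspace of $\mathfrak p^-+\mathfrak h=\mathfrak p^-\oplus\mathfrak h^+$. Then $\mathfrak f=(\mathfrak f\cap\mathfrak p^-)+\mathfrak h$. So $[\mathfrak f,\mathfrak f]$ is again an invariant subspace of $\mathfrak p^-+\mathfrak h$, and $\mathfrak f$ is a Lie algebra.

The groups $L\cap D$ and $H^\pm$ normalize $\mathfrak f$. By Lemma 2.3 and continuity,
$$\mathcal C\text{ normalizes }\mathfrak f. \tag{1}$$
We have $\mathfrak f\cap\mathfrak g^+=\mathfrak h^+$. Put $\mathfrak f^-=\mathfrak f\cap\mathfrak g^-$ and $F=\exp\mathfrak f^-\supset H^-$.

**Lemma 2.4.** Use the cross-section for $H^+$. If $g\in W^-$ and $\delta Z$ vanishes on $H^+g$, then $g\in F$.

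*Proof.* Let $\mathcal Y$ be the Zariski closure of $P^-H^+$ in $G$. The hypothesis gives $H^+g\subset\mathcal Y$. Hence $\mathcal Yg^j\subset\mathcal Y$ for all $j\ge0$.

Let $X=\log g$ and $v\in H^+$. The polynomial $(\delta Z)(v\exp tX)$ vanishes on $\mathbb F_p$ and has degree less than $p$, so it is zero. Thus $v\exp(tX)v^{-1}\in P^-H^+$ for small $t$, and $\mathrm{Ad}(v)X\in\mathfrak p^-+\mathfrak h$.

So the $\mathfrak h^+$-module generated by $X$ lies in $\mathfrak p^-+\mathfrak h$. The latter space is invariant under $\mathfrak h\cap\mathfrak p^-$. By the Poincaré–Birkhoff–Witt theorem, it contains the whole $\mathfrak h$-module generated by $X$. ∎

### Two extremal choices

**Lemma 2.5.** Let $U=\exp\mathfrak u$ be an exponential subgroup of $L$ of maximal dimension. The $L^u$-conjugates of $U$ generate a dense subgroup of $L^u$.

*Proof.* Let $N$ be the closed group they generate, and let $X$ be an exponent of $L$. The rational curve $\mathrm{Ad}(\exp tX)\mathfrak u$ in the Grassmannian has a limit $\mathfrak u'$ as $t\to\infty$. This limit is a Lie algebra of exponents of $N$, and $\exp(kX)$ normalizes it. The group $\exp(\mathfrak u')\exp(kX)$ is therefore unipotent. Lemma 2.1(a) and maximality give $X\in\mathfrak u'$. ∎

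**Lemma 2.6.** Let $\Sigma\subset L$ be a semigroup containing all exponential subgroups of $L$. Let $s\in\Sigma$ have the maximal number of slopes.

(a) If $g\in\Sigma\cap P^+$ has diagonal blocks of determinant $1$, then $g$ generates a relatively compact group.

(b) The exponents of $L\cap P^+$ form a Lie algebra $\mathfrak v$.

(c) The groups $V=\exp\mathfrak v$ and $H^-$ generate a dense subgroup of $L^u$.

*Proof.* (a) Otherwise some diagonal block $g_i$ has at least two slopes. The diagonal blocks of $s^Ng$ are $\pi^{-Nm_i}\kappa_i^Ng_i$. Take $N$ large with $\kappa^N$ close to $1$. Then $\kappa_i^Ng_i$ has the same slopes as $g_i$, and different blocks of $s^Ng$ have disjoint slopes. So $s^Ng\in\Sigma$ has more slopes than $s$, which is impossible.

(b) Consider a product $\exp(t_1X_1)\cdots\exp(t_mX_m)$, where the $X_j$ are exponents of $L\cap P^+$. By (a), the coefficients of its characteristic polynomial are bounded polynomials in the $t_j$. They are therefore constant, and every such product is unipotent. Apply Lemma 2.1(a).

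(c) Let $N$ be the closed group generated by $V$ and $H^-$. It contains $H^\pm$ and is normalized by $L\cap D$. By Lemma 2.3 it is normal in $L^u$.

Take $\mathfrak u$ as in Lemma 2.5 and replace it by a limit point of $\mathrm{Ad}(s^m)\mathfrak u$. It is now $a$-invariant, so $\mathfrak u=(\mathfrak u\cap\mathfrak h^-)+(\mathfrak u\cap\mathfrak v)$. Hence $\exp\mathfrak u\subset N$, and Lemma 2.5 gives $N=L^u$. ∎

## 3. The drift

Let $V=\exp\mathfrak v$ be exponential of dimension $d$, with a cross-section as in Lemma 2.2. A *scale* is a sequence of $\mathcal O$-lattices $\Lambda_r\subset\mathfrak v$, $r\ge0$, each a Lie subring, such that for some $C$
$$\pi^{-1}\Lambda_r\subset\Lambda_{r+1}\subset\pi^{-C}\Lambda_r .$$
The compact open subgroups $V_r=\exp\Lambda_r$ exhaust $V$. In the *standard scale*, $\Lambda_r$ is the Lie subring generated by $\mathfrak v\cap\pi^{-r}M_n(\mathcal O)$. Note that $\exp$ carries Haar measure on $\mathfrak v$ to Haar measure on $V$.

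Let $g_i\to1$ and $r_i\to\infty$. Choose linear isomorphisms $\alpha_i:k^d\to\mathfrak v$ with $\alpha_i\mathcal O^d=\Lambda_{r_i}$, and put $g_i(\tau)=\exp(\alpha_i\tau)g_i$. We say that *the drift converges* if the polynomials
$$\delta(g_i(\tau)),\qquad(\delta c)(g_i(\tau)),\qquad\alpha_i^{-1}(\delta Y)(g_i(\tau)) \tag{2}$$
all converge. Their degrees are at most $n^4$.

Let $\delta_\infty$ be the first limit, so that $\delta_\infty(0)=1$. On $\{\delta_\infty\ne0\}$ define the *drift map*
$$\varphi(\tau)=\lim c(g_i(\tau)).$$
It satisfies $\varphi(0)=1$ and $\delta\circ\varphi=\delta_\infty$. Hence it takes values in $G$, and $c\circ\varphi=\varphi$.

**Lemma 3.1.** Suppose the drift converges.

(a) If $w$ is a $V$-fixed vector in a rational representation of $G$, then $\varphi(\tau)w$ is a polynomial in $\tau$. If $f$ is a right $V$-invariant polynomial on $\mathfrak g$, then $f\circ\varphi$ is a polynomial of degree at most $n\deg f$.

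(b) Every $\varphi(\tau)$ normalizes $V$.

*Proof.* (a) We have $\varphi(\tau)w=\lim g_i(\tau)w$ and $f(\varphi(\tau))=\lim f(g_i(\tau))$. These are limits of polynomials of bounded degree.

(b) Fix $v\in V$ and write $v\,g_i(\tau)=g_i(\tau_i)$. In the coordinates $\alpha_i$ the BCH formula has integral coefficients, and $\alpha_i^{-1}\log v\to0$. Thus $\tau_i\to\tau$. It follows that $\delta$ and $\delta c$ take the same values at $v\varphi(\tau)$ and at $\varphi(\tau)$. So $V\varphi(\tau)\subset\varphi(\tau)V$, and equality follows by dimension. ∎

**Lemma 3.2.** Use the standard scale, and suppose $g_i\to1$ with $g_i\notin N_G(V)$. After passing to a subsequence, there are $r_i\to\infty$ for which the drift converges and $\varphi\not\equiv1$.

*Proof.* Call $r$ *small* for $g$ if the polynomials
$$\delta(\exp(\alpha\tau)g)-1,\qquad(\delta c)(\exp(\alpha\tau)g)-1$$
have norm less than $1$, where $\alpha\mathcal O^d=\Lambda_r$. This does not depend on the choice of $\alpha$.

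Each fixed $r$ is small for $g_i$ when $i$ is large. If every $r$ were small for $g_i$, both polynomials would be constant. That would give $Vg_i\subset g_iV$, contrary to assumption.

Let $r_i$ be the first $r$ that is not small for $g_i$. Since $\Lambda_{r_i}\subset\pi^{-C}\Lambda_{r_i-1}$, the first two sequences in (2) are bounded. Pass to a subsequence along which they converge. Their limits are not both $1$, so $\varphi\not\equiv1$.

It remains to bound the third sequence. Put $r=r_i-1$. It suffices to prove that, for large $i$,
$$Y(vg_i)\in\Lambda_r\qquad\text{for all }v\in V_r. \tag{3}$$
This holds for $v=1$. The group $V_r$ is generated by the elements $\exp X$ with $X\in\mathfrak v\cap\pi^{-r}M_n(\mathcal O)$. So assume (3) for $v$, and write
$$\exp(tX)vg_i=c(t)\exp Y(t),\qquad \delta(t)=\delta(\exp(tX)vg_i).$$
The polynomial $\log(\exp(tX)v)$ has coefficients in $\Lambda_r$. Since $r$ is small, $\delta(t)\in1+\pi\mathcal O[t]$ and $c(t)\in\mathrm{GL}_n(\mathcal O[[t]])$. Differentiating in $t$ gives
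$$\sum_{j=0}^{n-1}\frac{(\mathrm{ad}Y)^j\dot Y}{(j+1)!}=c^{-1}Xc-c^{-1}\dot c .$$
The left side has coefficients in $\mathfrak v$ and the right side in $\pi^{-r}M_n(\mathcal O)$. So both have coefficients in $\Lambda_r$.

Since $Y(0)\in\Lambda_r$, solving for $\dot Y$ shows inductively that the Taylor coefficients of $Y$ of order less than $p$ lie in $\Lambda_r$. But $\delta(t)Y(t)$ is a polynomial of degree at most $n^4<p$. All its coefficients therefore lie in $\Lambda_r$, and so $Y(1)\in\Lambda_r$. This proves (3). ∎

Now let $\mu$ be a $V$-invariant probability measure on $G/\Gamma$, and fix a scale. Call $x$ *generic* if the uniform measures on $V_rx$ converge to a $V$-ergodic probability measure $\mu_x$, with the same limit for this scale and for the standard one. By the martingale theorem almost every $x$ is generic, and $x\mapsto\mu_x$ is the ergodic decomposition. The generic set is $V$-invariant, and $\mu_{vx}=\mu_x$. Moreover,
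$$g\in N_G(V),\quad x\text{ and }gx\text{ generic}\quad\Longrightarrow\quad \mu_{gx}=g\mu_x. \tag{4}$$
Indeed, in the standard scale $gV_rg^{-1}$ has bounded index in $V_{r+C'}$ for some $C'$. So the $V$-invariant measure $g\mu_x$ is at most a constant times the ergodic measure $\mu_{gx}$.

**Lemma 3.3.** For each $\varepsilon>0$ there is a compact set $\Omega$ of generic points, with $\mu(\Omega)>1-\varepsilon$, that has the following property. If $x_i,g_ix_i\in\Omega$, $x_i\to x$, and the drift converges, then every $\varphi(\tau)$ preserves $\mu_x$.

*Proof.* By Lusin's theorem, for $m\ge1$ choose compact sets $K_m$ of generic points, with $\mu(K_m)>1-8^{-m}\varepsilon$, on which $x\mapsto\mu_x$ is continuous. Doob's maximal inequality gives a compact $\Omega\subset K_1$ of measure greater than $1-\varepsilon$ with the following property. For all $y\in\Omega$ and all $m,r$, the proportion of $v\in V_r$ with $vy\notin K_m$ is at most $2^{-m}$.

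Put $\beta_i(\tau)=\alpha_i^{-1}Y(g_i(\tau))$ and $\beta=\lim\beta_i$. The derivative of $\beta_i$ at $0$ is conjugate to that of $X\mapsto Y(\exp(X)g_i)$, which tends to the identity. So $\beta$ has Jacobian $1$ at $0$. By continuity, it suffices to treat the dense set of $\tau$ where $\delta_\infty$ and the Jacobian of $\beta$ are nonzero.

Let $B$ be a sufficiently small ball about such a $\tau$. By the inverse function theorem, for large $i$ the map $\beta_i$ is injective on $B$ and multiplies measure by a fixed nonzero constant. The sets $B$ and $\beta_i(B)$ are uniformly bounded. Hence $\exp(\alpha_iB)$ and $\exp(\alpha_i\beta_iB)$ lie in $V_{r_i+C'}$ for a fixed $C'$, and they fill a proportion of it that is bounded below.

Consequently, for one sufficiently large $m$, there are $\tau_i\in B$ with
$$y_i'=\exp(\alpha_i\tau_i)g_ix_i\in K_m,\qquad x_i'=\exp(\alpha_i\beta_i(\tau_i))x_i\in K_m .$$
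We have $y_i'=c(g_i(\tau_i))x_i'$. Passing to limits gives $y'=\varphi(\tau')x'$ with $\tau'\in B$ and $x',y'\in K_m$. By continuity on $K_m$ and $K_1$, $\mu_{x'}=\mu_{y'}=\mu_x$. Lemma 3.1(b) and (4) give $\varphi(\tau')\mu_x=\mu_x$. Now shrink $B$ to $\tau$. ∎

We also need a standard recurrence argument, as in Furstenberg's proof of the Borel density theorem.

**Lemma 3.4.** Let $u(t)=\exp tX$ act preserving a probability measure, and let $f$ be a measurable map to a projective space. Suppose that for all but finitely many $t$ we have $f(u(t)x)=\rho(t)f(x)$ almost everywhere, where $\rho(t)$ is an invertible matrix rational in $t$. Then $f\circ u(t)=f$ almost everywhere, for every $t$.

*Proof.* The point $\rho(t)f(x)$ has a limit as $t\to\infty$. Therefore
$$\int \mathrm{dist}(f\circ u(t_0),f)=\int \mathrm{dist}(f\circ u(t+t_0),f\circ u(t))\to0 .\qquad∎$$

## 4. Entropy and transversality

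In this section $\mu$ is as in Theorem A and $L$ is its stabilizer. Thus $\mu$ is $L^u$-ergodic. Fix $s\in L$ with at least two slopes, and let $\mu_x$ denote the $H^+$-ergodic components of $\mu$.

**Lemma 4.1.** For almost every $x$, the exponents of $\mathrm{Stab}(\mu_x)$ in $\mathfrak g^+$ are exactly $\mathfrak h^+$.

*Proof.* These exponents form a subspace $f(x)\supset\mathfrak h^+$. It depends upper semicontinuously on $\mu_x$, so $f$ is measurable. By (4), $f(zx)=\mathrm{Ad}(z)f(x)$ almost everywhere for each $z\in L\cap D$.

By Poincaré recurrence, $f(x)$ is almost surely a limit point of $\mathrm{Ad}(s^m)f(x)$, so it is $a$-invariant. Thus $f(sx)=\mathrm{Ad}(\kappa)f(x)$. Use a $\mathrm{GL}_n(\mathcal O)$-invariant metric on subspaces. For $h\in H^\pm$ and $m\in\mathbb Z$,
$$\int \mathrm{dist}(f\circ h,f)\,d\mu=\int \mathrm{dist}(f\circ s^mhs^{-m},f)\,d\mu .$$
The right side tends to $0$ as $m\to\mp\infty$. So $f$ is $H^\pm$-invariant.

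Let $X$ be an exponent of $L$. Lemma 2.3 now gives $f(\exp(tX)x)=\mathrm{Ad}(z(t))f(x)$, with $z(t)\in L\cap D$ rational in $t$. By Lemma 3.4, $f$ is $L^u$-invariant and hence constant. Its value consists of exponents of the stabilizer of $\mu=\int\mu_x\,d\mu$, so it equals $\mathfrak h^+$. ∎

**Lemma 4.2.** For each $\varepsilon>0$ there is a compact set $\Omega$ with $\mu(\Omega)>1-\varepsilon$ that has the following property. If
$$x_i,\,g_ix_i\in\Omega,\qquad g_i\to1,\qquad l_i\to\infty,\qquad a^{-l_i}g_ia^{l_i}\to g\in W^-,$$
then $g\in F$.

*Proof.* Apply Lemma 3.3 to $V=H^+$ with the scale $\Lambda_r=\mathrm{Ad}(a^r)(\mathfrak h^+\cap M_n(\mathcal O))$. Shrink $\Omega$ so that Lemma 4.1 holds at each of its points. We may assume $x_i\to x$.

Fix $\alpha$ with $\alpha\mathcal O^d=\Lambda_0$. Put $g_i^{(r)}=a^{-r}g_ia^r$ and
$$B_{i,r}(\tau)=(\delta Z)\big(\exp(\mathrm{Ad}(a^r)\alpha\tau)g_i\big)=\mathrm{Ad}(a^r)\,(\delta Z)\big(\exp(\alpha\tau)g_i^{(r)}\big).$$
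The first expression shows that $\|B_{i,r+1}\|\le C\|B_{i,r}\|$ for a fixed $C$, and that $B_{i,r}\to0$ for fixed $r$.

Suppose $g\notin F$. For fixed $j$ we have $g_i^{(l_i-j)}\to a^jga^{-j}\notin F$. By Lemma 2.4 and the second expression, $\|B_{i,l_i-j}\|\to\infty$.

Let $r_i\geq0$ be the first $r$ with $\|B_{i,r}\|\ge1$. Then $r_i\to\infty$ and $l_i-r_i\to\infty$. Along a subsequence, $B_{i,r_i}\to B_\infty\ne0$, with $B_\infty(0)=0$.

We also have $g_i^{(r_i)}\to1$. Its lower blocks are contracted from those of $g_i^{(l_i)}$, its upper blocks are contracted from those of $g_i$, and its diagonal blocks are those of $g_i$.

Take $\alpha_i=\mathrm{Ad}(a^{r_i})\alpha$. The cross-section is $a$-equivariant, so for every $\tau$
$$\delta(g_i(\tau))\to1,\quad b(g_i(\tau))\to1,\quad Z(g_i(\tau))\to B_\infty(\tau),\quad\alpha_i^{-1}Y(g_i(\tau))\to\tau .$$
The drift therefore converges, and $\varphi=\exp B_\infty$ preserves $\mu_x$. Apply Lemma 2.1(b) along lines through $0$, and then Lemma 4.1. This puts the values of $B_\infty$ in $\mathfrak h^+\cap\mathfrak r=0$, a contradiction. ∎

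**Proposition 4.3.** Suppose $|\det(\mathrm{Ad}\,s|_{\mathfrak f})|\ge1$. Then almost every $\mu_x$ is $F$-invariant. In particular $F=H^-$, and every $H^+$-invariant set is $H^-$-invariant modulo null sets.

*Proof.* Let $\mathcal E$ be the $\sigma$-algebra of $H^+$-invariant sets, which is $s$-invariant. For a compact subgroup $K$, let $\mu_x^K$ be the conditional measures for the join of $\mathcal E$ with the $\sigma$-algebra of $K$-invariant sets. For an open subgroup $J\subset K$ put
$$I(J|K)(x)=-\log\mu_x^K(Jx),\qquad h(J|K)=\int I(J|K)\,d\mu\le\log[K:J].$$
Conjugating both groups by $s$ leaves $h$ unchanged. Also, $\mu\{I(J|K)>\lambda\}\le[K:J]e^{-\lambda}$.

Put $W_j^\pm=s^{\mp j}W^\pm(\mathcal O)s^{\pm j}$ and $h^\pm=h(W_1^\pm|W_0^\pm)$.

*Step 1: $h^+=h^-$.* Let $K$ be compact and open, let $J=K\cap s^{-1}Ks$, and put $f(x)=\log\mu_x(Kx)$. Then
$$I(J|K)-I(J|s^{-1}Ks)=f-f\circ s .$$
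An integrable coboundary has integral zero, as one sees by truncating $f$. Hence
$$h(K\cap s^{-1}Ks\,|\,K)=h(K\cap sKs^{-1}\,|\,K). \tag{5}$$

Next we claim that $h(J_j|K_j)\to h(J|K)$ whenever $K_j\downarrow K$, $J_j\downarrow J$, $K_j=J_jK$ and $[K:J]<\infty$. Given $x$, choose a compact open $C\subset G/\Gamma$ with $C\cap Kx=Jx$. For large $j$ we then have $C\cap K_jx=J_jx$. There are only countably many compact open sets, so the increasing martingale theorem gives $I(J_j|K_j)\to I(J|K)$ almost everywhere. The tail bound above gives uniform integrability, which proves the claim.

Apply (5) to the compact open groups
$$K_j=W_j^-\,\big(1+\pi^j\mathfrak g^0(\mathcal O)\big)\,W_0^+,\qquad j\ge1 .$$
These are groups because $K_j-1$ is a block lattice that is closed under multiplication and nilpotent modulo $\pi$. By the claim, the left side of (5) tends to $h^+$. After conjugation by $s^{-j}$, the claim shows that the right side tends to $h^-$.

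*Step 2: a lower bound for $h^+$.* By Poincaré recurrence for $s^{-1}$ and discreteness of $\Gamma$, almost every point has trivial stabilizer in $W^+$. The measures $\mu_x^{W_0^+}$ are invariant under $H^+\cap W_0^+$. Each orbit of this group meets $W_1^+x$ in at most one orbit of $H^+\cap W_1^+$. Therefore
$$h^+\ge\log[H^+\cap W_0^+:H^+\cap W_1^+]=\log|\det(\mathrm{Ad}\,s|_{\mathfrak h^+})| .$$

*Step 3: an upper bound for $h^-$.* Take $\Omega_m$ from Lemma 4.2 with $\varepsilon=2^{-m}$. By Birkhoff's theorem there is a conull set $\mathcal X_1$ on which the frequency of visits of the forward $s$-orbit to $\Omega_m$ tends to $1$ as $m\to\infty$.

Let $x,gx\in\mathcal X_1$ with $g\in W^-$. For some $m$, both $s^ix$ and $s^igx$ lie in $\Omega_m$ for infinitely many $i$. Their displacement $g_i=s^igs^{-i}$ tends to $1$. Along a subsequence, $a^{-i}g_ia^i\to\kappa_\infty g\kappa_\infty^{-1}$, where $\kappa_\infty$ is a limit of powers of $\kappa$. Since $\kappa_\infty$ normalizes $F$, Lemma 4.2 gives $g\in F$.

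So $W_j^-$ and $F_j=F\cap W_j^-$ induce the same equivalence relation on $\mathcal X_1$. Hence
$$h^-=h(F_1|F_0)\le\log[F_0:F_1]=-\log|\det(\mathrm{Ad}\,s|_{\mathfrak f^-})| .$$

*Step 4: equality.* The hypothesis says that the upper bound in Step 3 is at most the lower bound in Step 2. By Step 1, equality holds throughout. The chain rule and $s$-invariance give $h(F_l|F_j)=\log[F_j:F_l]$ for all integers $l>j$.

Thus $\mu_x^{F_j}$ gives equal mass to all $F_l$-orbits in $F_jx$, for every $l>j$. It is therefore $F_j$-invariant. Averaging shows that $\mu_x$ is $F_j$-invariant, and we let $j\to-\infty$. ∎

**Proposition 4.4.** Suppose $F=H^-$ and every $L$-orbit is $\mu$-null. If $\mu(\Omega')>0.9$, there are $x_i,g_ix_i\in\Omega'$ with $g_i\to1$ and $g_i\in P^+\setminus L$.

*Proof.* Let $\Omega$ be the intersection of $\Omega'$ with the set given by Lemma 4.2 for $\varepsilon=0.1$. Put $H_0^-=H^-\cap W^-(\mathcal O)$. Let $\Omega_1$ consist of the points $x$ such that $hx\in\Omega$ for more than half of the $h\in H_0^-$. By Fubini's theorem, $\mu(\Omega_1)>0$. Since $L$-orbits are null, there are $y_i,e_iy_i\in\Omega_1$ with $e_i\to1$ and $e_i\notin L$.

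Apply Lemma 2.2 to $H^-$, with the order of the blocks reversed and with an $a$-invariant complement $\mathfrak r\subset\mathfrak g^-$. For $h\in H_0^-$ write
$$he_i=c(he_i)\,\omega_i(h),\qquad\omega_i(h)\in H^- .$$
In logarithmic coordinates, $\omega_i$ converges analytically to the identity. For large $i$ it is therefore a measure-preserving bijection of $H_0^-$.

Choose $h_i$ so that $x_i=\omega_i(h_i)y_i$ and $h_ie_iy_i$ both lie in $\Omega$. Their displacement is
$$g_i=c(h_ie_i)=b_i\exp Z_i,\qquad b_i\in P^+,\ Z_i\in\mathfrak r .$$
It tends to $1$ and is not in $L$.

Suppose $Z_i\ne0$ infinitely often. Along a subsequence, choose $l_i\to\infty$ with $\mathrm{Ad}(a^{-l_i})Z_i\to Z_\infty\in\mathfrak r\setminus\{0\}$. Then $a^{-l_i}g_ia^{l_i}\to\exp Z_\infty\notin F$, contradicting Lemma 4.2. Hence $g_i\in P^+$ for large $i$. ∎

If $s$ has only one slope, then $H^\pm=F=1$ and $P^+=G$. Propositions 4.3 and 4.4 then hold trivially.

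## 5. Proof of Theorem A

Let $L$ be the stabilizer of $\mu$. If some orbit $Lx$ has positive measure, it has full measure by ergodicity. Such an orbit is closed. Indeed, let $K\subset G$ be a compact open subgroup. The $(L\cap K)$-orbits in $Lx$ that lie in a given $K$-orbit have measure bounded below, so there are only finitely many of them.

We may therefore assume that every $L$-orbit is null, and derive a contradiction.

*Step 1: the extremal element.* Let $\Sigma$ be the set of $g\in\mathcal C$ such that
$$|\det(\mathrm{Ad}\,g|_E)|\ge1\quad\text{for every }\mathcal C\text{-invariant subspace }E\subset\mathfrak g .$$
It is a semigroup containing all exponential subgroups of $L$. Choose $s\in\Sigma$ with the maximal number of slopes, and let $V\supset H^+$ be as in Lemma 2.6.

By (1), Proposition 4.3 applies to $s$. So $F=H^-$, and $V$-invariant sets are $H^-$-invariant modulo null sets. By Lemma 2.6(c), $\mu$ is $V$-ergodic.

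*Step 2: a nonconstant drift.* Fix a cross-section for $V$, using a basis in which $V$ is upper triangular. Take $\Omega$ from Lemma 3.3 for the standard scale, with $\mu(\Omega)>0.9$. We may assume that the $V$-ergodic component at each point of $\Omega$ is $\mu$.

Proposition 4.4 gives $x_i,g_ix_i\in\Omega$ with $g_i\to1$ and $g_i\in P^+\setminus L$. By (4), $g_i\notin N_G(V)$. Lemmas 3.2 and 3.3 give a drift map $\varphi\not\equiv1$ with values in $L$.

Each map $t\mapsto\varphi(t\tau)$ is a curve in $L$, so the values of $\varphi$ lie in $\mathcal C$. They are limits of elements of $Vg_iV$. Hence they lie in $P^+$ and have diagonal blocks of determinant $1$.

*Step 3: all products of values of $\varphi$ are unipotent.* Fix $\tau_1,\dots,\tau_m$ in the domain of $\varphi$, and put
$$\Phi(t)=\varphi(t\tau_1)\cdots\varphi(t\tau_m).$$
Let $E\subset\mathfrak g$ be $\mathcal C$-invariant. The top exterior power of $E$ is fixed by $V$. By Lemma 3.1(a), $\det(\mathrm{Ad}\,\Phi(t)|_E)$ is a polynomial in $t$ with value $1$ at $0$. By the Jordan–Hölder theorem, only finitely many such polynomials occur as $E$ varies.

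Therefore $\Phi(t)\in\Sigma$ when $|t|$ is large. By Lemma 2.6(a), $\Phi(t)$ then generates a relatively compact group.

Let $\mathcal R$ be the space of right $V$-invariant polynomials on $\mathfrak g$ of degree at most $n^3$. The group $N_G(V)$ acts on $\mathcal R$ by right translation. The kernel of this action is $V$, because $\mathcal R$ contains $\delta$ and the entries of $\delta c$.

By Lemma 3.1, $\Phi(t)$ acts on $\mathcal R$ by a matrix that is polynomial in $t$. Its characteristic polynomial is bounded for large $|t|$, so it is independent of $t$. Thus $\Phi(1)$ acts unipotently on $\mathcal R$. Then $\Phi(1)^{p^j}\in V$ for some $j$, and $\Phi(1)$ is unipotent.

*Step 4: the contradiction.* Unipotent elements have $p$-power order, and the values of $\varphi$ normalize $V$. So the closed group $N\subset L\cap P^+$ generated by $V$ and these values is unipotent. By the definition of $\mathfrak v$, the exponents of $N$ are exactly $\mathfrak v$.

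Choose a basis in which $N$ is upper unitriangular. Apply Lemma 2.2 to $V$ in this basis, obtaining $\delta',Z',\mathfrak r'$. On $N$ we have $\delta'=1$ and $Z'\in\log N$.

By Lemma 3.1(a), $Z'(\varphi(t\tau))$ is a polynomial in $t$ of degree at most $n^4$. It vanishes at $0$. Since $N$ is closed, all its values lie in $\log N$. Lemma 2.1(b) puts its coefficients in $\mathfrak v\cap\mathfrak r'=0$.

Hence $\varphi(\tau)\in V$, and so $\varphi(\tau)=c(\varphi(\tau))=1$ for all $\tau$. This contradicts Step 2. ∎

## 6. Proof of Theorem B

The stabilizer of a homogeneous measure need not be algebraic. The next proposition supplies enough algebraic structure for linearization.

**Proposition 6.1.** Let $L\subset G$ be a closed subgroup, and let $\mathbf L$ be the smallest of the Zariski closures of its open subgroups. Then $\mathbf L(k)$ contains and normalizes $L^u$.

*Proof.* The group $\mathbf L$ is smooth and connected. Every open subgroup of $\exp(kX)$ is Zariski dense in it, so $L^u\subset\mathbf L(k)$. Replace $L$ by $L\cap\mathbf L(k)$. Now every open subgroup of $L$ is Zariski dense in $\mathbf L$.

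Apply Lemma 2.6 with $\Sigma=L^u$, obtaining $s$ and $V$. Let $\mathfrak l=\mathrm{Lie}\,\mathbf L$. Since $\mathbf L$ normalizes $\mathfrak h$, we have $[\mathfrak h,\mathfrak l]\subset\mathfrak h$. So $L^u$ acts trivially on $\mathfrak l/\mathfrak h$, and $\mathfrak l\cap\mathfrak g^\pm=\mathfrak h^\pm$. By dimension, $H^\pm$ is open in $\mathbf L(k)\cap W^\pm$. Contracting by $s^{\mp1}$ gives
$$\mathbf L(k)\cap W^\pm=H^\pm .$$

We claim that every $g\in L$ close to $1$ has its $W^+$-component in $H^+$. Otherwise, in the cross-section for $H^+$, there are $g_i\to1$ in $L$ with $Z(g_i)\neq0$. For suitable $l_i\to\infty$, a subsequence of $s^{l_i}c(g_i)s^{-l_i}$ tends to $\kappa_\infty\exp(Z_\infty)\kappa_\infty^{-1}$ with $0\neq Z_\infty\in\mathfrak r$. This limit lies in $(L\cap W^+)\setminus H^+$, which is empty. Transposition gives the same claim for $W^-$.

So every $g$ in some open subgroup of $L$ has the form $w^-zw^+$, where $w^\pm\in H^\pm$ and $z\in D$ normalizes $\mathfrak h^-$ and $\mathfrak v$. These conditions are Zariski closed on $\{\delta\neq0\}$. They therefore hold for all $g\in\mathbf L(k)$ with $\delta(g)\ne0$. By Lemma 2.6(c), each such $g$ normalizes $L^u$. Since $\mathbf L$ is irreducible and $\mathbf L(k)$ is Zariski dense in it, every element of $\mathbf L(k)$ is a quotient of two such elements. ∎

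We use two published estimates, both from Ghosh's function-field version [G] of the Kleinbock–Margulis method. Fix a number of variables $e$ and a bound on degrees.

- **(G1)** There are $C,\sigma>0$ such that, for every nonzero polynomial $f$ and every ball $B\subset k^e$, the proportion of $B$ on which $|f|\le\varepsilon\sup_B|f|$ is at most $C\varepsilon^\sigma$.
- **(G2)** For each $\eta>0$ there is a compact subset of $\mathrm{SL}_n(k)/\mathrm{SL}_n(A)$ with the following property. For every polynomial map $h:\mathcal O^e\to\mathrm{SL}_n(k)$ with $h(0)=1$, it contains $h(\tau)\mathrm{SL}_n(A)$ for all $\tau$ outside a set of measure $\eta$.

### Proof of part 1

After conjugating $U$ and its scale, we may assume $x=\Gamma$. Let $\nu_r$ be the uniform measure on $U_rx$. Finite-volume orbits are closed, so the map $G'/\Gamma\to\mathrm{SL}_n(k)/\mathrm{SL}_n(A)$ is proper. By (G2), the $\nu_r$ are tight. Let $\nu$ be a limit point. It is a $U$-invariant probability measure.

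Let $k_0=\mathbb F_q(\theta)$, and let $E$ range over the countably many representations of $\mathrm{SL}_n$ defined over $k_0$. Call the elements of $E(k_0)$ *rational vectors*. Put
$$d_E(h\Gamma)=\dim_{k_0}\{w\in E(k_0):hw\text{ is fixed by }U\}.$$

Let $M\supset U$ be the subgroup of $G'$ that fixes all $U$-fixed rational vectors in all $E$. By Noetherianity, $M$ is the stabilizer in $G'$ of a single rational vector. That vector has a closed discrete $\Gamma$-orbit. So $Mx\cong M/\Gamma_M$ is closed, where $\Gamma_M=M\cap\Gamma$, and it carries $\nu$.

*Step 1: $d_E(y)\le d_E(x)$ for $\nu$-almost every $y$.* Suppose instead that $\nu\{d_E=d\}>0$ for some $d>d_E(x)$.

Choose a $\Gamma$-invariant $A$-lattice $E_A\subset E(k_0)$. Let $\mathcal P(h\Gamma)$ be the discrete set of vectors $h(w_1\wedge\dots\wedge w_d)$, where $w_1,\dots,w_d$ is a basis of a direct summand of $E_A$. Put $S=\bigwedge^d(E(k)^U)$.

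Then $\mathcal P(x)\cap S=\emptyset$. If $d_E(y)=d$, then $\mathcal P(y)\cap S$ is a single $\mathbb F_q^\times$-orbit. Fix $T$ so that the set of such $y$ for which this orbit has norm at most $T$ has measure $\eta>0$.

Choose a complement $S'$ of $S$, and define the norms
$$\|w\|_\varepsilon=\max(\|w_S\|/T,\ \|w_{S'}\|/\varepsilon).$$
Fix $Q>1$. Let $\mathcal Y_\varepsilon$ be the set of $y$ such that $\{w\in\mathcal P(y):\|w\|_\varepsilon\le Q\}$ is a single $\mathbb F_q^\times$-orbit, and this orbit satisfies $\|w\|_\varepsilon\le1$. This set is open, because an open subgroup preserves $\|\cdot\|_\varepsilon$. By discreteness, for small $\varepsilon$ we have $\nu(\mathcal Y_\varepsilon)\ge\eta/2$ and $\|\cdot\|_\varepsilon>Q$ on $\mathcal P(x)$.

Parametrize $U_r$ by $u(\tau)=\exp(\alpha\tau)$, with $\tau\in\mathcal O^{\dim U}$. If $u(\tau)x\in\mathcal Y_\varepsilon$, there is $w\in\mathcal P(x)$, unique up to $\mathbb F_q^\times$, with $\|u(\tau)w\|_\varepsilon\le1$. Let $B_\tau$ be the largest ball about $\tau$ on which $\|u(\cdot)w\|_\varepsilon\le Q$. It omits $0$, so it is a proper subball of $\mathcal O^{\dim U}$.

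Every $\tau'\in B_\tau$ with $u(\tau')x\in\mathcal Y_\varepsilon$ has the same vector $w$ and the same ball. Distinct balls $B_\tau$ are therefore disjoint. Apply (G1) to a coordinate of $u(\cdot)w$ on the next larger ball. It shows that such $\tau'$ fill a proportion at most $C'Q^{-\sigma}$ of $B_\tau$, with $C'$ independent of $r,\varepsilon,Q$.

Summing over the balls gives $\nu_r(\mathcal Y_\varepsilon)\le C'Q^{-\sigma}$. Hence $\eta/2\le C'Q^{-\sigma}$, which is false for large $Q$.

*Step 2: $\nu$ is invariant under all $M$-conjugates of $U$.* Let $\mu$ be a $U$-ergodic component of $\nu$ for which all the inequalities of Step 1 hold almost everywhere. By Theorem A applied to $G/\Gamma_M$, $\mu$ is homogeneous, with stabilizer $L\subset M$.

Let $\mathbf L$ be as in Proposition 6.1. The open subgroup $L_1=L\cap\mathbf L(k)$ contains $U$. By ergodicity it is transitive on the support of $\mu$.

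Choose $y=mx$ in this support, with $m\in M$, satisfying all the inequalities of Step 1. Then $\Gamma_1=m^{-1}L_1m\cap\Gamma$ is a lattice in $m^{-1}L_1m$. Its Zariski closure is defined over $k_0$. By Chevalley's theorem, this closure is the stabilizer of a line $kw$, for a rational vector $w$ in some $E$.

Apply Lemma 3.4 to the continuous map $l\Gamma_1\mapsto l\cdot kw$. It shows that $m^{-1}Um$ fixes the line $kw$. Being unipotent, it fixes $w$.

Since $m^{-1}Um\subset M$, this group fixes all $U$-fixed rational vectors of $E$. Since $d_E(y)\le d_E(x)$, it fixes no other rational vectors. So $w$ is fixed by $U$, and hence by $M$.

It follows that $M$ lies in the Zariski closure of $\Gamma_1$, and so $M\subset\mathbf L(k)$. By Proposition 6.1, $L$ contains all $M$-conjugates of $U$. Averaging over the components proves Step 2.

*Step 3: identification of $\nu$.* Let $N$ be the closed group generated by the $M$-conjugates of $U$. It is normal in $M$. It is unimodular, since it is topologically generated by torsion elements. Put $J=\overline{N\Gamma_M}$, a closed subgroup of $M$. The closed orbit $Jx$ contains $Ux$ and carries $\nu$.

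The lift of $\nu$ to $J$ is left $N$-invariant. Because $N$ is normal and unimodular, the lift is also right $N$-invariant. It is right $\Gamma_M$-invariant as well, so it is a right Haar measure on $J$. Left translations by $J$ multiply it by constants, and these constants equal $1$ because $\nu$ is finite.

Thus $\nu$ is the $J$-invariant probability measure on $Jx$. It does not depend on the subsequence, so $\nu_r\to\nu$ and $\overline{Ux}=Jx$. ∎

### Proof of part 2

Again assume $x=\Gamma$. Put $L=\overline H$, so that $L=L^u$, and take $U\subset L$ as in Lemma 2.5.

Let $w$ be a rational vector not fixed by $L$. By Lemma 2.5, the set $\{h\in L:hUh^{-1}\text{ fixes }w\}$ is a proper Zariski closed subset of $L$. It has empty interior, because every open subgroup of $L=L^u$ is Zariski dense in $L$.

There are only countably many rational vectors. By Baire's theorem we may therefore conjugate $U$ in $L$ so that every $U$-fixed rational vector is $L$-fixed.

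In the notation of part 1, we now have $L\subset M$. Lemma 2.5 gives $L\subset N\subset J$. Hence
$$Jx=\overline{Ux}\subset\overline{Hx}\subset Jx .\qquad∎$$

## References

[DM] S. G. Dani and G. A. Margulis, *Limit distributions of orbits of unipotent flows and values of quadratic forms*, Adv. Soviet Math. 16 (1993), 91–137.

[EG] M. Einsiedler and A. Ghosh, *Rigidity of measures invariant under semisimple groups in positive characteristic*, Proc. London Math. Soc. 100 (2010).

[EM] M. Einsiedler and A. Mohammadi, *A joining classification and a special case of Raghunathan's conjecture in positive characteristic* (with an appendix by K. Wortman), J. Anal. Math. 116 (2012); arXiv:1010.5490.

[G] A. Ghosh, *Metric Diophantine approximation over a local field of positive characteristic*, J. Number Theory 124 (2007); arXiv:math/0508472.

[K] E. I. Khukhro, *p-Automorphisms of Finite p-Groups*, Cambridge University Press, 1998.

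[M1] A. Mohammadi, *Unipotent flows and isotropic quadratic forms in positive characteristic*, Int. Math. Res. Not. (2011).

[M2] A. Mohammadi, *Measures invariant under horospherical subgroups in positive characteristic*, J. Mod. Dyn. 5 (2011); arXiv:1010.5489.

[MS] A. Mohammadi and A. Salehi Golsefidy, *Characteristic free measure rigidity for the action of solvable groups on homogeneous spaces*, Geom. Funct. Anal. 28 (2018); arXiv:1612.00537.

[MT] G. A. Margulis and G. M. Tomanov, *Invariant measures for actions of unipotent groups over local fields on homogeneous spaces*, Invent. Math. 116 (1994), 347–392.

[N] M. V. Nori, *On subgroups of $\mathrm{GL}_n(\mathbb F_p)$*, Invent. Math. 88 (1987).

[R1] M. Ratner, *On Raghunathan's measure conjecture*, Ann. of Math. 134 (1991), 545–607.

[R2] M. Ratner, *Raghunathan's topological conjecture and distributions of unipotent flows*, Duke Math. J. 63 (1991).

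[R3] M. Ratner, *Raghunathan's conjectures for Cartesian products of real and p-adic Lie groups*, Duke Math. J. 77 (1995).

[T] G. Tomanov, *Orbits on homogeneous spaces of arithmetic origin and approximations*, Adv. Stud. Pure Math. 26 (2000), 265–297.
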